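\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\Dec}{\mathsf{Dec}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ntr}{\overline{\mathrm{tr}}}
\begin{document}

\title{\bf Polylogarithmic cost of fault-tolerant data access at the quantum-classical interface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The cost of giving a fault-tolerant quantum processor coherent access to $N$ arbitrary classical bits through a noisy memory device is derived, with both classical and quantum operations counted. It is shown that for every $\alpha>0$ the data can be encoded once, at cost $N^{1+\alpha}$, so that each later query with error $\delta$ costs $\poly(\log N,\log(1/\delta))$. It suffices that each call to the device have fidelity $1-1/\mathrm{polylog}\,N$; the noise may be coherent, persistent and data-dependent. Earlier protocols spend $\Omega(N)$ classical operations or $N^{\Omega(1)}$ device calls on every query. The encoding is also shown to be necessary: if each stored bit depends on at most $\ell$ data bits, the optimal cost of an accurate query is $N/\ell$ up to polylogarithmic factors.
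\end{abstract}

\section{Introduction}

A quantum algorithm can work on a user's data only after the basis states of its registers have been given classical referents. When these referents are arbitrary, as the entries of a directory are, they must be held in a table, and consulting the table is part of the computation. Fields \cite{fields} argued informally that an arbitrary assignment of $N$ referents imposes a classical cost of order $N$ on every run, and concluded that no algorithm using such an assignment offers a meaningful speed-up.

The question has since taken a precise form in the study of quantum random access memory (QRAM) \cite{glm,jr}. An error-corrected circuit for querying a general table uses $\Omega(N)$ gates. A specialized device that is not error-corrected may be much cheaper to operate. Bucket-brigade memories have infidelity only $O(\log^2N)$ times their component error rate \cite{hann}, and Jain, Dalzell and Hann \cite{jdh} have described a passive device using polylogarithmic time and energy per call. The remaining difficulty is to connect such a noisy device to a fault-tolerant processor. The protocol of Dalzell et al.\ \cite{dalzell} reaches error $\delta$ with $\mathrm{polylog}(N)/\delta$ calls, provided that the noise is independent of the data, but it recomputes and reloads the whole table during every query. Oracle distillation \cite{shen} avoids reloading, but uses $N^{\gamma}$ calls for a constant $\gamma>0$ and requires the noise to affect only a fraction of the address qubits. Dalzell et al.\ ask whether the classical and quantum costs can both be polylogarithmic. The linear classical cost is still reported as an obstacle in \cite{jdh,review}.

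This paper determines when that cost must be paid. Its first aim is to prove the part of the conclusion of \cite{fields} that is correct. If each stored bit depends on at most $\ell$ data bits, every protocol that substantially suppresses the noise of the device costs $\Omega(N/\ell)$ per query (Theorem~\ref{lower}). Its second and main aim is to remove the cost. It is shown that, after one encoding at cost $N^{1+\alpha}$, a query costs $\poly(\log N,\log(1/\delta))$ operations of all kinds, whenever the noise per call is below a fixed inverse power of $\log N$ (Theorem~\ref{main}). This answers the question of \cite{dalzell} affirmatively for such devices. It follows that any $L$-step program that writes its memory classically and reads it in superposition can be run reliably at total cost $O(L^{1+\alpha})$, with data definition included (Theorem~\ref{programs}).

The construction uses established tools. Evaluating a low-degree extension \cite{bfls} along a random curve hides the point of evaluation \cite{bf,bfkr}. This is a standard method of private information retrieval \cite{cgks}, where Beimel, Ishai and Malkin \cite{bim} showed that preprocessing removes an otherwise linear server cost. A superposition of curves is a codeword of a quantum polynomial code \cite{abo,cgl}, and such codes are known to have transversal phase gates of low degree \cite{kt,gg}. The step taken here is to combine these facts, so that the query to an \textit{arbitrary} table becomes transversal on a code of polylogarithmic length, and to show that the fidelity of the device is then the only property of its noise that needs to be controlled.

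\section{Notation}

Logarithms are to base 2, and $N=2^n$ with $n\ge1$. The user's data are a table $f:\{0,1\}^n\to\{0,1\}$, and a \textit{query} is the unitary
\begin{equation}
V_f:\ket{x}\longmapsto(-1)^{f(x)}\ket{x}.
\end{equation}
The operation $\ket{x,c}\mapsto\ket{x,c\oplus f(x)}$ is the query to the table $(x,c)\mapsto cf(x)$, conjugated by a Hadamard gate. Longer entries can be read one bit at a time.

The machine has three parts. The \textit{controller} is a classical random access machine with words of $O(n)$ bits. The \textit{processor} is an error-corrected quantum computer; it is described at the logical level, where its operations are taken to be exact. The \textit{device} holds a table $g$ of $M$ one-bit cells, and a \textit{call} is its noisy attempt to apply $V_g$ to a register $A$ of dimension $M$. A \textit{data definition} is a map $f\mapsto g_f$ specifying what is stored. Each controller instruction, logical gate, measurement, call and loading of a cell has unit cost. Charging $\poly(n)$ for each would change none of the conclusions.

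The \textit{environment} $E$ comprises the internal state of the device, its surroundings, and everything that the machine has discarded. A call is an isometry $W:A\otimes E\to A\otimes E'$, and $E'$ is the environment of the next call. The isometry may depend on the data and may vary from call to call. It is \textit{exact} if $W=V_g\otimes B$ for some $B$. Three kinds of noise of strength $\eta$ will be considered.

\begin{description}
\item[(S)] \textit{Stochastic failure.} A random set $J$ of calls, independent of the input, fails, and $\Pr[S\subseteq J]\le\eta^{|S|}$ for every set $S$ of calls. Calls outside $J$ are exact. Calls in $J$ are arbitrary.
\item[(F)] \textit{Bounded infidelity.} Every call has entanglement fidelity at least $1-\eta^2$, whatever the state of the environment. That is, if $\ket{\Phi}$ is a maximally entangled state of $A$ and a reference system, then $\|\bra{\Phi}V_g^\dagger W\ket{\Phi}\ket{e}\|^2\ge1-\eta^2$ for every unit vector $\ket{e}\in E$.
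\item[(W)] \textit{Stochastic failure with noisy wires.} In addition to whole calls, individual address qubits of a call may fail. A failed qubit interacts arbitrarily with $E$ before and after the call. Any $i$ given calls and $j$ given qubits all fail with probability at most $\eta^ip_0^j$, where $p_0$ is a constant.
\end{description}

When several tables are stored, each is held in its own device, and the noise assumption applies to each.

A procedure implements $V_f$ with \textit{error} $\delta$ if, on every joint state of the address, a reference system and the environment, its output is within trace distance $\delta$ of the output of $V_f$ together with some fixed channel on the environment alone. In particular, its diamond distance from $V_f$ is at most $2\delta$.

\section{Data definition by local encodings}

The usual data definition stores $f$ itself. More generally, let $f^x$ denote $f$ with entry $x$ flipped, and let
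\begin{equation}
S_{f,x}=\{y: g_f(y)\ne g_{f^x}(y)\}.
\end{equation}
A data definition has \textit{reach} $\ell$ if, for every $f$, each cell belongs to at most $\ell$ of the sets $S_{f,x}$. This holds whenever each cell depends on at most $\ell$ data bits. All stored bits that depend on $f$ count as cells here, including those in the controller's memory, and their number is unrestricted.

A device \textit{leaks at rate} $p>0$ if each call, independently with probability $p$, measures its address in the computational basis, and is otherwise exact. This is noise of type (S) with $\eta=p$. The controller may even be told that a leak has occurred and which address was found.

The protocols allowed in this section are adaptive. At each of finitely many steps, the classical record so far selects one of three actions: an arbitrary quantum operation or measurement independent of $f$, a classical read of a cell, or a call. The call may use any table in which each entry is a known bit, or a cell of $g_f$ plus a known bit, arranged as the record dictates. Only reads and calls are charged. Rearranging the memory, and loading it with tables computed from earlier reads as in \cite{dalzell}, are therefore free.

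Suppose that such a protocol makes at most $T$ reads and calls and implements every $V_f$ with error $\delta$. A lower bound on $T$ follows from two requirements: the record must reveal almost nothing about the address, and yet the protocol must consult the cells relevant to that address. The second is quantified by a hybrid argument \cite{bbbv}, as in the bounds for search with a noisy oracle \cite{rs,rosmanis}.

Purify the protocol to an isometry $R_f$ that keeps the record in the environment. For two address states $\phi$ and $\phi_*$, run it on $(\ket0\phi+\ket1\phi_*)/\sqrt2$, the first qubit being a reference. The output has fidelity at least $1-\delta$ with the ideal output. Projecting on the latter gives an environment vector $e$ such that
\[
\|R_f\phi-V_f\phi\otimes e\|^2+\|R_f\phi_*-V_f\phi_*\otimes e\|^2\le2\delta .
\]
The two norms thus sum to at most $2\sqrt\delta$. If $Q$ is any event determined by the record, applying its projector and the triangle inequality gives $\sqrt{\Pr_{f,\phi}[Q]}\le\sqrt{\Pr_{f,\phi_*}[Q]}+2\sqrt\delta$. Hence
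\begin{equation}\label{private}
\Pr\nolimits_{f,\phi}[Q]\le2\Pr\nolimits_{f,\phi_*}[Q]+8\delta .
\end{equation}

Now fix $f$ and $x$, let $x'$ differ from $x$ in the last bit, and compare the runs with data $f$ and $f^x$ on the input $\phi_x=(\ket x+\ket{x'})/\sqrt2$. In what follows, primes on states and probabilities refer to the run with $f^x$. The ideal outputs are orthogonal, so the final purified states satisfy $|\langle\Psi|\Psi'\rangle|\le2\sqrt\delta$. Call a record \textit{exposed} once a cell of $S_{f,x}$ has been read, or an address pointing to such a cell has leaked. Let $\mu$ and $\nu$ be the probabilities that exposure first occurs by a leak and by a read, respectively.

Let $\psi$ and $\psi'$ be the unnormalized, unexposed parts of the two states before some step. Split $\psi$ orthogonally as $\psi_c+\psi_r+\psi_o$. In $\psi_c$ the step is a call whose address points into $S_{f,x}$, in $\psi_r$ it is a read of a cell of $S_{f,x}$, and $\psi_o$ is the remainder. Split $\psi'$ likewise. The step acts by the same isometry on $\psi_o$ and $\psi'_o$, and it exposes $\psi_r$ and $\psi'_r$. The parts $\psi_c$ and $\psi'_c$ stay unexposed with amplitude $\sqrt{1-p}$ and acquire opposite signs. They remain orthogonal to the images of $\psi_o$ and $\psi'_o$, because a call preserves the earlier record and the address. The inner product of the unexposed parts therefore changes by at most
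\[
2\|\psi_c\|\|\psi'_c\|+\|\psi_r\|\|\psi'_r\|
\le\|\psi_c\|^2+\|\psi'_c\|^2+\tfrac12\left(\|\psi_r\|^2+\|\psi'_r\|^2\right).
\]
Summed over the steps, $\|\psi_c\|^2$ gives $\mu/p$ and $\|\psi_r\|^2$ gives $\nu$. The inner product starts at 1. At the end, the exposed parts contribute at most $(\mu+\nu+\mu'+\nu')/2$ in modulus to $\langle\Psi|\Psi'\rangle$. Since $p\le1$,
\begin{equation}\label{progress}
1-2\sqrt\delta\le\frac{3}{2p}(\mu+\mu')+(\nu+\nu').
\end{equation}

Average over uniform $f$ and $x$. Because $S_{f,x}=S_{f^x,x}$, primed and unprimed probabilities have the same averages $\bar\mu$ and $\bar\nu$. Fix one input $\phi_*$, and let $T_c$ and $T_r$ be the mean numbers of calls and reads on that input, so that $T_c+T_r\le T$. The mean number of leaks is $pT_c$, and each leak or read exposes at most $\ell$ of the $N$ sets $S_{f,x}$. Apply Eq.~\ref{private} to the events that some leak, or some read, meets $S_{f,x}$. This gives
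\[
\bar\mu\le\frac{2\ell pT_c}{N}+8\delta,\qquad\bar\nu\le\frac{2\ell T_r}{N}+8\delta .
\]
Equation~\ref{progress} then yields $1-2\sqrt\delta\le6\ell T/N+40\delta/p$. If $\delta\le p/200$, it follows that $6\ell T/N>0.65$. This proves:

\begin{theorem}\label{lower}
If the data definition has reach $\ell$ and the device leaks at rate $p>0$, then every protocol that implements all $V_f$ with error at most $p/200$ makes at least $N/(10\ell)$ calls and classical reads.
\end{theorem}

For data stored entry by entry, $\ell=1$. A linear cost of the kind asserted in \cite{fields} and incurred in \cite{dalzell} is then unavoidable, however small the leak rate to be suppressed.

\section{Data definition by a global encoding}

Theorem~\ref{lower} leaves open the use of cells that depend on all of the data. Fix $\alpha,\beta>0$ with $\alpha\beta>1$, and choose $\rho>0$ and $\alpha'$ with $(1+\rho)/\beta<\alpha'<\alpha$. Throughout this section $n$ is sufficiently large in terms of these constants. Put
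\begin{equation}\label{param}
b=\lceil\beta\log n\rceil,\quad h=2^b,\quad m=\lceil n/b\rceil,\quad d=mh,\quad t=\lceil n^\rho\rceil .
\end{equation}
Let $q=2^s$ be the power of two with $2td\le q<4td$, and let $K=q-1$. Then $d=\Theta(n^{1+\beta}/\log n)$ and $K\ge4t+1$. Moreover $s\le b+\log(4tm)\le(1+\alpha')b$.

Write the elements of the field $\F_q$ as $s$-bit strings, using an $\F_2$-basis whose first element is 1. Let $\tau:\F_q\to\F_2$ be the first coordinate, and let $H$ be the span of the first $b$ basis elements. Padding with zeros identifies each address $x$ with a point of $H^m$; extend $f$ by zero to the rest of $H^m$. Let $F$ be the polynomial over $\F_q$, of degree less than $h$ in each of $m$ variables, that agrees with $f$ on $H^m$. The data definition is
\begin{equation}\label{def}
g(y)=\tau(F(y)),\qquad y\in\F_q^m .
\end{equation}
Thus $g(x)=f(x)$ at every address, and an implementation of $V_g$ is also an implementation of $V_f$. The number of cells is
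\begin{equation}\label{size}
M=q^m\le2^{s(n/b+1)}\le qN^{1+\alpha'} .
\end{equation}
The table is computed by interpolating in one variable at a time. Each of the $m$ passes produces at most $M$ values, each a linear combination of $h$ earlier ones. The cost is $M\,\poly(n)\le N^{1+\alpha}$.

The address is protected by a polynomial code \cite{abo}. A \textit{curve} is an $m$-tuple $\gamma$ of univariate polynomials over $\F_q$ of degree at most $2t$. Define
\begin{equation}
\Enc\ket y=q^{-tm}\sum_{\gamma:\,\gamma(0)=y}\ \bigotimes_{a\in\F_q\setminus\{0\}}\ket{\gamma(a)} .
\end{equation}
The $K$ tensor factors are called \textit{shares}; each is a full address register for the device. Evaluation of curves is injective and $\F_2$-linear, so $\Enc$ is implemented by $\poly(n)$ Hadamard and CNOT gates. Three properties of this encoding are needed.

First, the query is transversal. For every curve, $F(\gamma(\cdot))$ has degree at most $2tm(h-1)\le q-2$. Since $\sum_{a\in\F_q}a^j=0$ for $0\le j\le q-2$, the values of this polynomial sum to zero over $\F_q$. Applying $\tau$ gives $g(\gamma(0))=\sum_{a\ne0}g(\gamma(a))$ modulo 2. Every term of $\Enc\ket y$ therefore receives the same sign when $V_g$ is applied to all shares:
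\begin{equation}\label{trans}
V_g^{\otimes K}\,\Enc=\Enc\,V_g .
\end{equation}
Equivalently, Diagram 1 commutes. Its top row is the operation that the user specifies, and its bottom row is the operation that the device attempts.

\[
\begin{array}{ccc}
\ket{\psi}&\xrightarrow{\qquad V_f\qquad}&V_f\ket{\psi}\\[4pt]
\llap{$\scriptstyle\Enc$}\Big\downarrow&&\Big\downarrow\rlap{$\scriptstyle\Enc$}\\[4pt]
\Enc\ket{\psi}&\xrightarrow{\quad\ V_g^{\otimes K}\quad\ }&\Enc\,V_f\ket{\psi}
\end{array}
\]
\begin{center}\textit{Diagram 1}\end{center}

Second, errors on any $t$ shares can be corrected. The code is a CSS code, and its $m$ coordinates can be decoded separately. Bit errors are decoded in a Reed--Solomon code of distance $K-2t\ge2t+1$. A phase error labelled by $(z_a)\in\F_q^K$ has syndrome $\sum_az_aa^j$, $1\le j\le2t$. Any $2t$ columns of the matrix $(a^j)$ are independent, so this syndrome determines every $z$ of weight at most $t$. Both decodings take time $\poly(n)$ \cite{massey}. Let $\Dec$ measure the syndromes, apply the correction if one is found, invert the encoding circuit, and discard everything except the address. With the discarded systems placed in the environment, $\Dec$ is an isometry. Expansion in Pauli operators shows that for every operator $X$ on at most $t$ shares there is a vector $v_X$ such that
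\begin{equation}\label{correct}
\Dec\,X\,\Enc=I\otimes\ket{v_X}.
\end{equation}

Third, any $2t$ shares are maximally mixed and uncorrelated with the input. Let $\ntr$ denote the trace divided by the dimension. For an operator $X$ on a set $S$ of at most $2t$ shares,
\begin{equation}\label{mixed}
\Enc^\dagger X\,\Enc=\ntr(X)\,I .
\end{equation}
Indeed, two curves contribute to a matrix element only if they agree outside $S$. They then agree at $K-2t\ge2t+1$ or more points, and are equal. Given $\gamma(0)$, the values of a uniform curve on $S$ are uniform by interpolation, and Eq.~\ref{mixed} follows.

The procedure can now be specified. A \textit{level-0 call} is a call to the device. A \textit{level-$(k+1)$ call} applies $\Enc$, then a level-$k$ call to each of the $K$ shares in turn, and then $\Dec$. Equation~\ref{trans} holds on all of $\F_q^m$, so every level has the same target $V_g$ and uses the same stored table. The three kinds of noise are treated in turn below.

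\subsection{Case 1: Stochastic failure of calls}

Say that a level-$(k+1)$ call fails if more than $t$ of its level-$k$ calls fail. By Eqs.~\ref{trans} and \ref{correct} and induction, a call that does not fail is exact. Suppose that the failures at level $k$ satisfy (S) with strength $\eta_k$. Distinct calls at level $k+1$ are built from disjoint sets of calls at level $k$. A union bound over the choices of $t+1$ failures in each shows that level $k+1$ satisfies (S) with strength
\begin{equation}\label{rec}
\binom K{t+1}\eta_k^{t+1}\le(11d\,\eta_k)^{t+1}=:\eta_{k+1}.
\end{equation}
Here $\binom K{t+1}\le(eK/(t+1))^{t+1}$ and $K<4td$ have been used.

Start from $\eta_0=2n^{-1-\beta}$; the factor 2 is reserved for Case 3. For large $n$, $11d\eta_0\le1/2$, and hence $\eta_1\le2^{-(t+1)}\le(11d)^{-2}$. For $k\ge1$ it follows inductively that $11d\eta_k\le\sqrt{\eta_k}$ and $\eta_{k+1}\le\eta_k^{t/2}$. Thus
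\begin{equation}
\eta_k\le2^{-(t/2)^k}\qquad(k\ge1).
\end{equation}
Take the least $k\ge1$ with $(t/2)^k\ge\log(2/\delta)$. A level-$k$ call then fails with probability at most $\eta_k\le\delta/2$. There is a constant $c$ with $K\le(t/2)^c$, so the number of device calls is
\begin{equation}\label{count}
K^k\le\bigl(t\log(2/\delta)\bigr)^c .
\end{equation}
The procedure contains at most $K^k$ encodings and decodings, each of cost $\poly(n)$. Its total cost is therefore $\poly(n,\log(1/\delta))$.

\subsection{Case 2: Arbitrary noise of bounded infidelity}

Under (F) no call need ever be exact, and the device may be permanently wrong at some addresses. The recursion of Eq.~\ref{rec} nevertheless holds. The proof is a fault-path expansion \cite{agp}, in which Eq.~\ref{mixed} allows the usual worst-case norm of a fault to be replaced by its average over addresses.

Suppose that the level-$k$ calls satisfy (F) with strength $\eta_k$. Let $W_1,\dots,W_K$ be those within one level-$(k+1)$ call, in order of time, acting on shares $A_1,\dots,A_K$. Define
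\[
B_i=\ntr_{A_i}(V_g^\dagger W_i),\qquad U_i=V_g\otimes B_i,\qquad\Delta_i=W_i-U_i .
\]
The operator $B_i=\bra\Phi V_g^\dagger W_i\ket\Phi$ acts on the environment alone. It is a contraction, and (F) states that $B_i^\dagger B_i\ge(1-\eta_k^2)I$. Expanding $\Delta_i^\dagger\Delta_i$ and using $W_i^\dagger W_i=I$ gives
\begin{equation}\label{avg}
\ntr_{A_i}(\Delta_i^\dagger\Delta_i)=I-B_i^\dagger B_i\le\eta_k^2I .
\end{equation}

For $S\subseteq\{1,\dots,j\}$, let $Y_S^{(j)}$ be the time-ordered product over $i\le j$ whose $i$th factor is $\Delta_i$ if $i\in S$ and $U_i$ otherwise. Expand $W_K\cdots W_1$, and group the terms having more than $t$ factors $\Delta_i$ by the positions of the first $t+1$ of them:
\begin{equation}\label{paths}
W_K\cdots W_1=\sum_{|S|\le t}Y_S^{(K)}+\sum_{|S|=t+1}W_K\cdots W_{\max S+1}\,Y_S^{(\max S)} .
\end{equation}
Each term of the first sum is $V_g^{\otimes K}$ followed by an operator on at most $t$ shares and the environment. By Eqs.~\ref{trans} and \ref{correct}, this sum becomes $V_g\otimes C$ when placed between $\Dec$ and $\Enc$, for some operator $C$ on the environment.

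Consider a term of the second sum applied after $\Enc$, and let $j=\max S$. The later isometries $W_i$ do not change its norm. Nor do the unitaries $V_g$ on shares outside $S$, which commute with the other factors of $Y_S^{(j)}$. What remains is $Z=X_j\cdots X_1$, where $X_i=\Delta_i$ for $i\in S$ and $X_i=B_i$ otherwise. It acts on the environment and on $t+1\le2t$ shares, so Eq.~\ref{mixed} gives
\[
\Enc^\dagger Z^\dagger Z\,\Enc=I\otimes\ntr_S\bigl(X_1^\dagger\cdots X_j^\dagger X_j\cdots X_1\bigr).
\]
The right side can be bounded from the innermost pair of factors outward. If $i\in S$, no earlier factor acts on $A_i$, so the trace over $A_i$ applies to $\Delta_i^\dagger\Delta_i$ alone and is at most $\eta_k^2I$ by Eq.~\ref{avg}. If $i\notin S$, then $B_i^\dagger B_i\le I$. Conjugation and partial trace preserve operator inequalities, so $\|Z\,\Enc\|\le\eta_k^{t+1}$. The level-$(k+1)$ call $\widetilde W=\Dec\,W_K\cdots W_1\Enc$ therefore satisfies
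\begin{equation}\label{close}
\|\widetilde W-V_g\otimes C\|\le\binom K{t+1}\eta_k^{t+1}\le\eta_{k+1}
\end{equation}
in operator norm.

By Eq.~\ref{close}, the part of $\widetilde W\ket\Phi\ket e$ orthogonal to the subspace $V_g\ket\Phi\otimes E'$ has norm at most $\eta_{k+1}$. Level $k+1$ thus satisfies (F) with strength $\eta_{k+1}$, which completes the induction.

Equation~\ref{close} also bounds the error on every input. Since $\widetilde W$ is an isometry, the spectrum of $(C^\dagger C)^{1/2}$ lies within $\eta_{k+1}$ of 1. The isometry $C'=C(C^\dagger C)^{-1/2}$ then satisfies $\|\widetilde W-V_g\otimes C'\|\le2\eta_{k+1}$. The trace distance of two pure states is at most their Euclidean distance. A call at the level $k$ chosen in Case 1 therefore has error at most $2\eta_k\le\delta$, at the same cost as before.

\subsection{Case 3: Constant noise on every address qubit}

Qubits must leave the protection of the processor to enter the device, and may then suffer noise at a constant rate. Almost every call is affected by such noise. It can be removed by building a decoder into the data definition.

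Choose $\theta>0$ with $(1+\theta)(1+\alpha')<1+\alpha$, and let $s'=\lceil(1+\theta)s\rceil$. Calderbank and Shor \cite{cs} showed that, at all sufficiently large lengths, binary CSS codes correcting errors on a fraction $\kappa$ of their qubits exist at any rate below $1-2H_2(2\kappa)$, where $H_2$ is the binary entropy. For a small constant $\kappa>0$ there is thus a CSS code that encodes $s$ qubits in $s'$ and corrects $\lfloor\kappa s'\rfloor$ errors. As $s'=O(\log n)$, it can be found by exhaustive search in time $N^{o(1)}$ and decoded in time $\poly(n)$.

For $z\in\{0,1\}^{s'}$, set $\lambda(z)=u$ if $z$ is within Hamming distance $\kappa s'$ of the support of the codeword for $u\in\F_q$, and set $\lambda(z)=0$ if there is no such $u$. The distance of the code makes $u$ unique. Store the table
\begin{equation}
\hat g(z_1,\dots,z_m)=g\bigl(\lambda(z_1),\dots,\lambda(z_m)\bigr).
\end{equation}
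It has $2^{s'm}\le N^{(1+\theta)(1+\alpha')+o(1)}$ cells, so it can also be computed and loaded at cost at most $N^{1+\alpha}$.

A level-0 call now encodes each of the $m$ coordinates in the inner code, by an isometry $\Enc_0$, calls the device with table $\hat g$, and decodes. If a Pauli operator $P$ acts on at most $\kappa s'$ qubits of each block, the definition of $\lambda$ gives $V_{\hat g}P\,\Enc_0=P\,\Enc_0V_g$. Suppose that the device call does not fail and that no block has more than $\kappa s'$ failed qubits. Expanding the faults in Pauli operators, those before the call can be moved after it, where all of them are corrected. The level-0 call is then exact.

Take $p_0=16^{-1/\kappa}$. Any other level-0 call has a witness, consisting of either a failed device call or $\lfloor\kappa s'\rfloor+1$ failed qubits in one block. A union bound over one witness for each call shows that the level-0 calls satisfy (S) with strength
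\[
\eta+m\,2^{s'}p_0^{\kappa s'}\le\eta+mq^{-3}\le\eta+d^{-2}.
\]
For $\eta\le n^{-1-\beta}$ and large $n$ this is at most $\eta_0$, and Case 1 applies.

\subsection{Resulting costs}

The three cases together prove the main result.

\begin{theorem}\label{main}
Let $\alpha,\beta>0$ satisfy $\alpha\beta>1$. There is a constant $p_0>0$ such that the following holds for all sufficiently large $n$, under each of the noise models {\rm(S)}, {\rm(F)} and {\rm(W)} with $\eta\le n^{-1-\beta}$. Every table $f$ of $N=2^n$ bits can be encoded and loaded, at cost at most $N^{1+\alpha}$, so that for every $\delta\in(0,1)$ the query $V_f$ can be implemented with error $\delta$ at total classical and quantum cost $\poly(n,\log(1/\delta))$. The stored table does not depend on $\delta$. During queries the controller neither reads nor rewrites it, and the processor uses only Clifford gates and Pauli measurements.
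\end{theorem}

The errors of successive queries add, by the triangle inequality under (F) and by the union bound under (S) and (W). The theorem does not conflict with the no-go theorem of \cite{jr}, which concerns resource states prepared independently of the address. Here the device acts on shares of the address itself.

Smaller tables can be treated with the same $b,t,d$ and $q$. For a table with $n'\le n$ address bits, use $\lceil n'/b\rceil\le m$ variables. The error analysis is unchanged, and by Eq.~\ref{size} the cost of definition under (S) or (F) is
\begin{equation}\label{small}
2^{(1+\alpha')n'}\,\poly(n).
\end{equation}

This makes Theorem~\ref{lower} tight for every reach. Theorem~\ref{main} covers $\ell=N$. For $\ell<N$, write $x=(j,z)$, where $z$ has $\lfloor\log\ell\rfloor$ bits, and encode each table $(z,c)\mapsto cf(j,z)$ separately. Every cell then depends on at most $\ell$ data bits. For each of the at most $2N/\ell$ values of $j$, compute a qubit $c$ indicating whether the address begins with $j$, query the $j$th table with error $\delta/N$, and uncompute $c$. The product of these operations is $V_f$, which proves:

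\begin{corollary}
Fix $\beta>0$. Let the device leak at rate $p\le n^{-1-\beta}$, let $N^{-O(1)}\le\delta\le p/200$, and let $1\le\ell\le N$. For large $n$, the least cost of a query with error $\delta$, over all data definitions of reach $\ell$, lies between $N/(10\ell)$ and $(N/\ell)\,\poly(n)$.
\end{corollary}

With polynomial storage, $\beta$ can be arbitrarily small, so the tolerated failure rate approaches $1/n$. No other linear sharing of the address corrects a much larger fraction of its shares. The argument is a version of the relation between erasure tolerance and the Clifford hierarchy found by Pastawski and Yoshida \cite{py}.

In a general linear sharing, a uniform vector $u$ over $\F_2$ determines a uniform secret $\pi_0u\in\F_2^D$ and shares $\pi_1u,\dots,\pi_Ku$ through linear maps. The addresses are $N$ fixed points of $\F_2^D$. Suppose that any $r\ge1$ shares are jointly independent of the secret, as is necessary for correcting $r$ leaks. Suppose also that all queries are transversal: every $f$ has a Boolean extension $G$ to $\F_2^D$ with $G(\pi_0u)=\sum_ag_a(\pi_au)$ modulo 2 for all $u$, for some tables $g_a$.

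Divide the shares into $k=\lceil K/r\rceil$ groups of size at most $r$. Given $v_1,\dots,v_k\in\F_2^D$, independence provides vectors $u_j$ with $\pi_0u_j=v_j$ whose shares in group $j$ vanish. Taking finite differences along $u_1,\dots,u_k$ annihilates every term $g_a(\pi_au)$. All $k$-fold differences of $G$ therefore vanish, so $G$ has degree at most $k-1<K/r$. The polynomials of this degree form a space of dimension at most $(D+1)^{k-1}$, which must be at least $N$. Hence:

\begin{proposition}\label{limit}
Every such sharing satisfies $r/K<\log(D+1)/n$. In particular, $r/K=O((\log n)/n)$ if $D=\poly(n)$.
\end{proposition}

\section{Data definition for quantum programs}

The example used in \cite{fields} is Grover search \cite{grover} of an unordered directory with $N$ entries of $O(n)$ bits. Once the directory has been encoded, the run-time parameter is simply the key sought. Each iteration reads an entry in superposition, compares it with the key and uncomputes the read. The measured index is interpreted by one classical access to an array. By Theorem~\ref{main} with $\delta=1/N$, the whole run costs $\sqrt N\,\poly(n)$, so the quadratic saving survives both the noise and the classical overhead.

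A classical machine that is allowed preprocessing could sort a directory, so an unconditional speed-up requires a different task. Given $N$ distinct records of $O(n)$ bits and a black-box predicate on ordered pairs of records, consider deciding whether some pair satisfies the predicate. The predicate is supplied as a unit-cost subroutine of the processor. Classically this is the OR of $N^2$ unknown bits, and it requires $\Omega(N^2)$ evaluations. Quantum search \cite{bbht} uses $O(N)$ iterations, each of cost $\poly(n)$. A single run therefore costs $N^{1+\alpha}\poly(n)$, \textit{including} the data definition. For $\alpha<1$ this is a polynomial speed-up with arbitrary referents, which the conclusion of \cite{fields} would exclude.

A general program also changes its data, and a global encoding is expensive to recompute. The logarithmic method of Bentley and Saxe \cite{bs} amortizes this expense. Consider a program of at most $L$ steps, with an initially zero memory of bits whose addresses have $w=O(\log L)$ bits. Each step is a classical instruction, a quantum gate or measurement, a classical write, or a read $\ket{x,c}\mapsto\ket{x,c\oplus f(x)}$ of the current contents $f$. Loading the input counts as a sequence of writes. Use the parameters of Eq.~\ref{param} with $n=\lceil\log(4wL)\rceil$.

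The controller keeps a classical copy of the nonzero entries in a search tree, and lists the addresses of those writes that change a bit. Then $f(x)$ is the parity of the number of occurrences of $x$ in the list. The list is divided into batches whose sizes are distinct powers of two. A new entry forms a batch of size one, and batches of equal size are merged. A batch of size $2^j$ is thus created at most $L/2^j$ times.

When a batch is created, the addresses occurring in it an odd number of times are sorted, and the array is padded with a sentinel to $2^j$ entries of $w+1$ bits. Bitwise reading of this array requires a table of at most $4w2^j\le2^n$ bits, which is encoded by Eq.~\ref{def}. By Eq.~\ref{small}, all of the encodings together cost at most
\[
\sum_{j\le\log L}\frac{L}{2^j}\,(4w2^j)^{1+\alpha'}\poly(n)\le L^{1+\alpha'}\poly(\log L).
\]

To execute a read, the processor performs a reversible binary search for $x$ in each batch, adds the membership bit to $c$, and reverses the search. This takes $O(w\log^2L)$ queries. Giving each query error $1/L^3$ makes the total error at most $1/L$ for large $L$, and each read then costs $\poly(\log L)$. Since $\alpha'<\alpha$, this proves:

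\begin{theorem}\label{programs}
Let $\alpha,\beta>0$ satisfy $\alpha\beta>1$, and let $L$ be sufficiently large. Every $L$-step program with classical writes and quantum reads, on addresses of $w=O(\log L)$ bits, can be executed with error at most $1/L$ at total cost $O(L^{1+\alpha})$, including all encoding and loading. The execution uses $O(\log L)$ devices satisfying {\rm(S)} or {\rm(F)} with $\eta\le\lceil\log(4wL)\rceil^{-1-\beta}$.
\end{theorem}

\section{Conclusions}

The cost of reliable quantum access to arbitrary classical data is governed by how the data are defined. Data stored entry by entry cost $\Omega(N)$ per accurate query, and data stored with reach $\ell$ cost $N/\ell$ up to polylogarithmic factors. One global encoding, of cost $N^{1+\alpha}$, makes every later query polylogarithmic in both the size of the table and the inverse error. By Theorem~\ref{programs} with $\alpha$ sufficiently small, any polynomial speed-up obtained with ideal quantum access to classical memory, with loading counted, is retained with devices of sufficiently small inverse-polylogarithmic noise.

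These results have three limitations. They concern the interface and assume the device: the noise bound must hold at every call, including whatever resetting the hardware needs, and no particular hardware has been analyzed here. They are asymptotic, and a small storage exponent $\alpha$ is paid for by a large power of $\log N$ in the query cost and in the required accuracy. Finally, they require a fidelity close to one, whereas the protocol of \cite{dalzell} accepts fidelity $1/\poly(n)$ when the noise is independent of the data. In that regime, their protocol can be run on $g$ with error $n^{-2-2\beta}$ and used as the level-0 call of Case 2. This lowers its quantum cost from $\poly(n)/\delta$ to $\poly(n,\log(1/\delta))$, but its classical cost remains at least linear.

Whether polylogarithmic total cost and polynomial storage are compatible when whole calls fail with constant probability is not settled here. Proposition~\ref{limit} suggests that this would require more than a transversal query on a linearly shared address.

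\section*{Statement regarding conflict of interest}

No conflicting interests are declared.

\end{document}
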